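# Volatility under microstructure noise: the sharp threshold for asymptotic equivalence, and efficiency for non-Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reiß proved that observing a martingale under Gaussian measurement error is asymptotically equivalent to a white noise experiment if the volatility has Hölder exponent $\alpha>(1+\sqrt5)/4$. He left the range $[1/3,(1+\sqrt5)/4]$ open. We show that the threshold is $1/2$. Equivalence holds for all $\alpha>1/2$, while for $\alpha\le1/2$ the model is not equivalent to any Gaussian shift. We prove this for general smooth noise densities, including the Cauchy density. The noise enters only through its Fisher information $I$. The efficiency bound for integrated volatility is therefore $8I^{-1/2}\int\sigma^3$, which is strictly below the usual benchmark unless the noise is Gaussian. Finally, we construct an estimator that attains this variance without knowing the noise law, allowing stochastic volatility and leverage.

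## 1. Introduction

We observe
$$Y_i=X_{i/n}+\xi_i,\quad i=1,\dots,n,\qquad X_t=\int_0^t\sigma_s\,dB_s .$$
The errors $\xi_i$ are i.i.d. with density $f$ and independent of the Brownian motion $B$. Put $\theta=\sigma^2$, $\psi=-f'/f$ and $I=E\psi(\xi_1)^2$. Except in Theorem 4, $\theta$ is an unknown deterministic function.

Fix $0<c<R$. For $\alpha\in(0,1]$ let
$$\mathcal S_\alpha=\Big\{\theta:[0,1]\to[c,\infty)\ :\ \|\theta\|_\infty+\sup_{x\ne y}\frac{|\theta(x)-\theta(y)|}{|x-y|^\alpha}\le R\Big\}.$$
Write $\mathcal E_n^f$ for the experiment of observing $(Y_i)$, and $\mathcal G_n$ for the experiment of observing
$$dZ_t=\sqrt{2\sigma(t)}\,dt+(nI)^{-1/4}\,dW_t,\qquad t\in[0,1].$$
Le Cam's distance is denoted by $\Delta$.

### Previous results

For $N(0,\delta^2)$ noise we have $I=\delta^{-2}$. In this case Gloter and Jacod [5] proved local asymptotic normality for parametric volatility. Reiß [12] proved that $\Delta(\mathcal E_n^f,\mathcal G_n)\to0$ on $\mathcal S_\alpha$ for $\alpha>(1+\sqrt5)/4\approx0.81$, and that this fails for $\alpha<1/3$. He called the remaining range "a challenging open problem". He also derived the efficiency bound $8\delta\int\sigma^3$ for estimating $\int\sigma^2$, and noted that non-Gaussian noise requires different tools.

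For general noise of variance $\delta^2$ and stochastic volatility, Jacod and Mykland [7] came within a factor of about 1.07 of the variance $8\delta\int\sigma^3$. Altmeyer and Bibinger [1] attained it, assuming eight noise moments. They call their estimator *quasi-efficient*, because the lower bound was available only for Gaussian noise and deterministic or independent volatility.

Grama and Nussbaum [6] proved equivalence for regression with non-Gaussian errors. Their theorem requires a signal of Hölder exponent above $1/2$, so it does not apply to the paths of $X$.

### New results

Theorems 1–3 assume the following condition.

**(R)** The density $f$ is positive and $C^3$. The variables $\psi(\xi_1)$, $\psi'(\xi_1)$ and $\sup_{|u|\le1}|\psi''(\xi_1+u)|$ have moments of all orders.

No moment of $\xi_1$ itself is needed. Finite Gaussian mixtures, the logistic law and all Student laws satisfy (R). The condition implies $E\psi(\xi_1)=0$ and $E\psi'(\xi_1)=I$.

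A *Gaussian shift* is an experiment in which one observes $m(\theta)$ plus Gaussian white noise in some Hilbert space. The map $m$ is arbitrary.

**Theorem 1 (sharp threshold).** Let the parameter set be $\mathcal S_\alpha$.

(a) If $\alpha>1/2$, then for every $\epsilon>0$
$$\Delta(\mathcal E_n^f,\mathcal G_n)=O\big(n^{-\frac{2\alpha-1}{16\alpha+8}+\epsilon}\big).$$

(b) If $\alpha\le1/2$, then $\liminf_n\Delta(\mathcal E_n^f,\mathcal H_n)>0$ for every sequence of Gaussian shifts $\mathcal H_n$.

Locally, the reduction to Gaussian noise requires no smoothness. Let $U(\theta_0,v)$ be the set of measurable $\theta:[0,1]\to[c,R]$ with $\|\theta-\theta_0\|_\infty\le v$.

**Theorem 2 (local universality).** For every $\epsilon>0$ there is a constant $C$ with the following property. For all measurable $\theta_0:[0,1]\to[c,R]$ and all $v\ge n^{-1/2}$,
$$\Delta\big(\mathcal E_n^f,\mathcal E_n^{N(0,1/I)}\big)\le C\,v\,n^{1/8+\epsilon}\qquad\text{on }U(\theta_0,v).$$

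**Theorem 3 (efficiency bound).** Let $\theta_0=\sigma_0^2$ be continuous and positive. The local experiments with $\theta=\theta_0+n^{-1/4}g$, $g\in C[0,1]$, converge weakly to the Gaussian shift with squared norm $\frac{\sqrt I}{8}\int g^2\sigma_0^{-3}$. Hence the convolution and local asymptotic minimax theorems hold for $\int\sigma^2$, with rate $n^{-1/4}$ and variance
$$8I^{-1/2}\int_0^1\sigma_0^3(t)\,dt .$$

**Theorem 4 (adaptive attainment).** Let $X_t=X_0+\int_0^t\mu_s\,ds+\int_0^t\sigma_s\,dB_s$ on a space with filtration $(\mathcal F_t)$. Assume that $\mu$ is progressively measurable and locally bounded, and that $\sigma$ is adapted, continuous and positive. Let the noise be i.i.d. and independent of $\mathcal F_1$, with $E\xi_1^8<\infty$ and finite Fisher information $I$. Condition (R) is not required. The estimator $\widehat{IV}_n$ of Section 7, which depends on the data alone, satisfies
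$$n^{1/4}\Big(\widehat{IV}_n-\int_0^1\sigma_t^2\,dt\Big)\longrightarrow MN\Big(0,\ 8I^{-1/2}\int_0^1\sigma_t^3\,dt\Big)\qquad\mathcal F_1\text{-stably in law}.$$

The variance in [1] is larger by the factor $\delta\sqrt I$. This factor equals one only for Gaussian noise. It is $\sqrt2$ for Laplace noise, and it is unbounded over mixtures of two narrow normal laws. With leverage we prove the upper bound of Theorem 4 only; the lower bound of Theorem 3 is at a fixed volatility path.

### Method

We cut the data into slightly more than $n^{1/4}$ blocks. On a parameter ball of radius $v$, each comparison of two block experiments costs $O(v)$ in Hellinger distance. The total cost is about $vn^{1/8}$, and $\theta$ can be estimated with accuracy $o(n^{-1/8})$ when $\alpha>1/2$.

There are two main steps. The first is an exact formula comparing the likelihood with a Gaussian likelihood evaluated at $X_{i/n}+\psi(\xi_i)/I$ (Section 4). The second is a multiscale coupling of the dependent scores with white noise (Section 5). It removes the need to freeze $\theta$ on blocks, which is what limits the argument in [12].

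The use of smaller and larger block experiments comes from [5]. Coupling of likelihoods and the globalisation scheme come from Nussbaum [11].

## 2. Block experiments

Multiplying the data by $\sqrt I$ replaces $\theta$ by $I\theta$ and $I$ by $1$. **In Sections 2–6 we therefore assume $I=1$.**

Put $N=\sqrt n$ and fix $\tau\in(0,1/10)$. Split $\{1,\dots,n\}$ into $K=\lfloor N^{1/2+\tau}\rfloor$ consecutive blocks whose lengths differ by at most one. For a block of length $m$ put $L=m/N$. We consider $\theta\in U(\theta_0,v)$ with $N^{-1}\le v\le N^{-1/4}$. Then
$$m\asymp N^{3/2-\tau},\qquad L\asymp N^{1/2-\tau},\qquad v^2L\lesssim N^{-\tau}. \tag{1}$$
All estimates are for large $N$ and are uniform in the block, $\theta_0$, $\theta$ and $v$. The subscript $0$ refers to $\theta_0$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-q})$ for every $q$. We write $V\prec a$ if $|V|\le N^\epsilon a$ w.o.p. for every $\epsilon>0$. Suppose $\zeta$ has independent centred coordinates with bounded moments of each order. Then Rosenthal's inequality gives $\langle a,\zeta\rangle\prec|a|$, simultaneously for polynomially many vectors $a$.

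### Upper and lower blocks

The increments of the data are $w_i+\xi_i-\xi_{i-1}$, with $\xi_0=0$. Here the $w_i\sim N(0,\theta_i/N^2)$ are independent and $\theta_i=n\int_{(i-1)/n}^{i/n}\theta$.

Number the indices of a block $1,\dots,m$. Let $D^+$ be the $m\times(m-1)$ matrix given by $(D^+u)_i=u_i-u_{i-1}$, with $u_0=u_m=0$. Let $D^-$ be $D^+$ without its first and last rows. The *upper* and *lower block experiments* observe
$$z=w+D\xi,\qquad \xi=(\xi_1,\dots,\xi_{m-1}),$$
with $D=D^+$ and $D=D^-$ respectively. The vector $w$ is restricted to the rows of $D$.

Let $\mathcal P_f^\pm$ be the products of these experiments over all blocks. The lower blocks are independent subvectors of the observed increments. The observed increments can in turn be generated from the upper blocks by simulating the $K$ missing noise variables. So, in order of informativeness,
$$\mathcal P_f^-\ \preceq\ \mathcal E_n^f\ \preceq\ \mathcal P_f^+. \tag{2}$$

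With $\Theta=\operatorname{diag}(\theta_i)$, define
$$G_\theta=(\Theta+N^2DD^\top)^{-1},\qquad A_\theta=\mathrm{Id}+N^2D^\top\Theta^{-1}D.$$
The quadratic forms of $G_\theta^{-1}$ and $A_\theta$ both dominate a constant multiple of
$$\mathcal Q(u)=|u|^2+N^2\sum_i(u_{i+1}-u_i)^2 .$$
For vectors of length at least $N$,
$$(u_i-u_j)^2\le|i-j|N^{-2}\mathcal Q(u),\qquad u_i^2\lesssim N^{-1}\mathcal Q(u). \tag{3}$$
The first bound is Cauchy–Schwarz. The second follows from it, because some $j$ within distance $N$ of $i$ has $u_j^2\le|u|^2/N$. By duality, $(G_\theta)_{ii}\lesssim1/N$.

### A coupling criterion

For a block experiment $(P_\theta)$ let $\ell_\theta=\log(dP_\theta/dP_0)$. Call the experiment *tame* if
$$P_0(|\ell_\theta|>1)+P_\theta(|\ell_\theta|>1)\lesssim v^2 .$$
Call two block experiments *matched* if both are tame and there is a coupling of $P_0$ and $P_0'$, not depending on $\theta$, such that
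$$E\min(1,|\ell_\theta-\ell'_\theta|^2)\lesssim v^2 .$$

**Lemma 5.** Two products of at most $K$ block experiments, matched factor by factor, are at Le Cam distance $O(v\sqrt K)$.

*Proof.* Let $\Omega$ be the event that $|\ell_\theta|>1$ or $|\ell_\theta'|>1$. Then
$$E\,e^{\ell_\theta}1_\Omega\le eP(\Omega)+P_\theta(\ell_\theta>1)\lesssim v^2,$$
and likewise for $\ell'_\theta$. Hence $E(e^{\ell_\theta/2}-e^{\ell'_\theta/2})^2\lesssim v^2$.

Couple the blocks independently. Squared Hellinger distances are subadditive over products, so the full likelihood ratios satisfy $E|\Lambda_\theta-\Lambda'_\theta|\lesssim v\sqrt K$.

The conditional law of the second observation given the first is a Markov kernel. It maps $P_\theta$ to the measure with density $E[\Lambda_\theta\mid\text{second observation}]$. This density is within $E|\Lambda_\theta-\Lambda_\theta'|$ of $\Lambda'_\theta$ in $L^1$. The other direction is symmetric. ∎

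## 3. Gaussian blocks

In this section the noise is standard normal, so $z\sim N(0,N^{-2}G_\theta^{-1})$. Write $G=G_0$. The vector $\zeta=NG^{1/2}z$ is standard normal under $\theta_0$. For vectors $g,g'$ put
$$B_g=G^{1/2}\operatorname{diag}(g)G^{1/2},\qquad F(g)=\tfrac12(\zeta^\top B_g\zeta-\operatorname{tr}B_g),$$
$$J(g,g')=E_0F(g)F(g')=\tfrac12\sum_{i,j}g_ig'_jG_{ij}^2 .$$
Since $\|G\|\lesssim1$ and $(G^2)_{ii}\lesssim G_{ii}\lesssim1/N$,
$$\|B_g\|\lesssim\|g\|_\infty,\qquad \|B_g\|_{HS}^2=2J(g,g)\lesssim|g|^2/N. \tag{4}$$

Let $s$ be the diagonal of $\Theta-\Theta_0$. Under $\theta$ we have $\zeta\sim N(0,\mathrm{Id}+B_s)$. In an eigenbasis of $B_s$, with eigenvalues $\lambda_j$, the log-likelihood ratio is
$$\ell^G_\theta=\tfrac12\sum_j\Big[(\zeta_j^2-1)\frac{\lambda_j}{1+\lambda_j}+\frac{\lambda_j}{1+\lambda_j}-\log(1+\lambda_j)\Big].$$
By (4), $\max|\lambda_j|\lesssim v$ and $\sum\lambda_j^2\lesssim v^2L$. Taylor expansion and (1) give, for every $q<\infty$,
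$$\ell_\theta^G=F(s)-\tfrac12J(s,s)+r,\qquad\|r\|_{L^q}\lesssim v^2\sqrt L+v^3L\lesssim v^2\sqrt L\lesssim v. \tag{5}$$
In particular $\ell^G_\theta\prec N^{-\tau/2}$ under $\theta_0$. Exchanging $\theta$ and $\theta_0$ shows that Gaussian blocks are tame.

**Lemma 6.** The upper and lower Gaussian blocks are matched.

*Proof.* Define $\zeta$ and $B_s$ from the upper block. Observing the lower block amounts to observing $\Pi\zeta$, where $\Pi$ is an orthogonal projection of corank two that does not depend on $\theta$. So (5) holds for the lower block with $\Pi B_s\Pi$ in place of $B_s$.

The matrix $B_s-\Pi B_s\Pi$ has rank at most four and norm $O(v)$. Therefore
$$\|B_s\|_{HS}^2-\|\Pi B_s\Pi\|_{HS}^2=\|B_s-\Pi B_s\Pi\|_{HS}^2\lesssim v^2 .$$
The two log-likelihood ratios thus differ by $O(v)$ in $L^2$. ∎

For a lower block with constant $\theta_0=t$, the information is nearly diagonal.

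**Lemma 7.** Let $DD^\top$ be the $p\times p$ tridiagonal matrix with entries $-1,2,-1$, where $N\le p\le N^3$. Let $t$ lie in a fixed compact subset of $(0,\infty)$. Put $G=(t\,\mathrm{Id}+N^2DD^\top)^{-1}$ and $\iota=(8Nt^{3/2})^{-1}$. Then for every interval $E$ of indices,
$$\sum_j\Big|\tfrac12\sum_{i\in E}G_{ij}^2-\iota1_E(j)\Big|\lesssim1. \tag{6}$$
If $p/N\to\infty$, then also $G_{ij}\gtrsim1/N$ whenever $i,j\in[p/4,3p/4]$ and $|i-j|\le2N$.

*Proof.* Define $\rho\in(0,1)$ by $\rho+\rho^{-1}=2+t/N^2$, so that $-\log\rho\asymp1/N$. The Green function on $\mathbb Z$ is
$$\gamma(k)=\rho^{|k|}(t^2+4tN^2)^{-1/2}.$$
With $P=p+1$, the method of images gives
$$G_{ij}=\sum_{r\in\mathbb Z}\big[\gamma(i-j+2rP)-\gamma(i+j+2rP)\big].$$
Hence $|G_{ij}-\gamma(i-j)|\lesssim N^{-1}(\rho^{i+j}+\rho^{2P-i-j})$. This proves the last assertion. It also gives $\sum_{i,j}|G_{ij}^2-\gamma(i-j)^2|\lesssim1$.

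Replacing $\sum_{i\in E}\gamma(i-j)^2$ by $1_E(j)\sum_k\gamma(k)^2$ costs $O(\sum_k|k|\gamma(k)^2)=O(1)$ after summation over $j$. Finally, by the resolvent identity,
$$\sum_k\gamma(k)^2=-\partial_t\gamma(0)=\frac{t+2N^2}{(t^2+4tN^2)^{3/2}}=2\iota+O(N^{-3}).\qquad∎$$

## 4. Removing the non-Gaussianity

**Proposition 8.** For both $D=D^+$ and $D=D^-$, and for arbitrary $\theta_0$, the block with noise density $f$ is matched with the Gaussian block on $U(\theta_0,v)$.

*Proof.* Generate $z=w+D\xi$ under $\theta_0$. Put $\eta_i=\psi(\xi_i)$ and $\tilde z=w+D\eta$. The $\eta_i$ are i.i.d. with mean zero and variance one. Let $p_\theta$ and $q_\theta$ be the densities of the block observation under noise $f$ and under Gaussian noise. Let $\varphi_\theta$ be the density of $N(0,\Theta/N^2)$. For $h\in\mathbb R^{m-1}$ define
$$\|h\|_*=N^{1/2}\|h\|_\infty+N\max_{i\ne j}\frac{|h_i-h_j|}{|i-j|^{1/2}},\qquad\mathcal C=\{h:\|h\|_*\le N^{\tau/8}\}.$$

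**Step 1: an exact formula.** We have
$$p_\theta(z)=\int\varphi_\theta(z-Du)\prod_if(u_i)\,du .$$
Substitute $u=\xi+h$, and let $p_\theta^{\mathcal C}$ be the part of the integral with $h\in\mathcal C$. Put
$$\mathcal R(h)=\sum_i\Big[\log\frac{f(\xi_i+h_i)}{f(\xi_i)}+\eta_ih_i+\tfrac12h_i^2\Big].$$
Then
$$p_\theta^{\mathcal C}=\prod_if(\xi_i)\int_{\mathcal C}\varphi_\theta(w-Dh)\,e^{-\langle\eta,h\rangle-|h|^2/2}\,e^{\mathcal R(h)}\,dh .$$

Consider the function $h\mapsto\varphi_\theta(w-Dh)e^{-\langle\eta,h\rangle-|h|^2/2}$. Its integral is $q_\theta(\tilde z)$ times a factor that does not depend on $\theta$. After normalisation it is the Gaussian density with covariance $A_\theta^{-1}$ and mean $A_\theta^{-1}(N^2D^\top\Theta^{-1}w-\eta)$.

Write $w=\Theta_0^{1/2}a_0/N$, and let $a_1,a_2$ be new independent standard normal vectors. Given $(w,\xi)$, the vector
$$h_\theta=A_\theta^{-1}\big(ND^\top\Theta^{-1}\Theta_0^{1/2}a_0-\eta+ND^\top\Theta^{-1/2}a_1+a_2\big)$$
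has exactly this Gaussian law. With $E'$ denoting integration over $(a_1,a_2)$, we obtain
$$\frac{p_\theta^{\mathcal C}}{p_0^{\mathcal C}}=\frac{q_\theta(\tilde z)}{q_0(\tilde z)}\cdot\frac{E'[e^{\mathcal R(h_\theta)}1_{\mathcal C}(h_\theta)]}{E'[e^{\mathcal R(h_0)}1_{\mathcal C}(h_0)]}. \tag{7}$$

**Step 2: the size of $h_\theta$.** Let $A=A_0$. We have
$$\|A^{-1/2}\|\le1,\qquad\|NDA^{-1/2}\|\lesssim1,\qquad\|A^{-1/2}A_\theta A^{-1/2}-\mathrm{Id}\|\lesssim v.$$
Hence $h_\theta=A^{-1/2}T_\theta\,(a_0,\eta,a_1,a_2)$ for deterministic matrices with $\|T_\theta\|\lesssim1$ and $\|T_\theta-T_0\|\lesssim v$.

By (3) and duality, the coordinate vectors satisfy
$$|A^{-1/2}\mathbf e_i|\lesssim N^{-1/2},\qquad|A^{-1/2}(\mathbf e_i-\mathbf e_j)|\lesssim|i-j|^{1/2}/N.$$
Rosenthal's inequality gives
$$\|h_\theta\|_*\prec1,\qquad\|h_\theta-h_0\|_*\prec v. \tag{8}$$

**Step 3: $\mathcal R$ is Lipschitz on $\mathcal C$.** Put $\kappa_i=1-\psi'(\xi_i)$, and define
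$$\kappa^*=\max_{\text{intervals }E}|E|^{-1/2}\Big|\sum_{i\in E}\kappa_i\Big|,\qquad\Psi=\max_i\sup_{|u|\le1}|\psi''(\xi_i+u)|.$$
Both are $\prec1$. For $h\in\mathcal C$ and any $g$, Taylor's formula gives
$$|\langle\nabla\mathcal R(h),g\rangle|\le\Big|\sum_i\kappa_ih_ig_i\Big|+\Psi\,mN^{-3/2}\|h\|_*^2\|g\|_* .$$

To bound the sum, normalise $\|h\|_*=\|g\|_*=1$ and put $x_i=h_ig_i$. Then $|x_i|\le N^{-1}$ and $|x_i-x_j|\le2N^{-3/2}|i-j|^{1/2}$. Let $x^{(r)}$ be $x$ frozen at the first point of each dyadic interval of length $2^r$. We use $0\le r\le r_0=\lceil\log_2N\rceil$.

The difference $x^{(r)}-x^{(r+1)}$ is constant on each of $O(m2^{-r})$ intervals of length at most $2^r$, and it has size $O(N^{-3/2}2^{r/2})$. Its inner product with $\kappa$ is therefore $O(\kappa^*mN^{-3/2})$. The same bound holds for $x^{(r_0)}$. Summing over $r$,
$$\Big|\sum_i\kappa_ih_ig_i\Big|\lesssim\kappa^*(\log N)\,mN^{-3/2}\|h\|_*\|g\|_* .$$

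Now $mN^{-3/2}\lesssim N^{-\tau}$. So w.o.p. $\mathcal R$ is $N^{-\tau/2}$-Lipschitz for $\|\cdot\|_*$ on the convex set $\mathcal C$. Since $\mathcal R(0)=0$, also $|\mathcal R|\le1$ on $\mathcal C$.

By (8) and Markov's inequality, w.o.p. the event
$$\{h_\theta,h_0\in\mathcal C,\ \|h_\theta-h_0\|_*\le vN^{\tau/2}\}$$
has conditional probability at least $1-N^{-2}$ given $(w,\xi)$. Thus (7) yields, w.o.p.,
$$p_\theta^{\mathcal C}/p_0^{\mathcal C}=(1+O(v))\,q_\theta(\tilde z)/q_0(\tilde z). \tag{9}$$

**Step 4: the complement of $\mathcal C$.** Choose $\chi(x)=\arctan(x-x_0)$ with $E\chi(\xi_1)=0$. Choose $b$ with $P(|\xi_1|\le b)\ge3/4$, and put $\lambda=N^{\tau/10}$. Call $u$ *admissible for $z$* if both of the following hold:

- For each $l$, every sum of $l$ consecutive coordinates of $z-Du$ is at most $\lambda\sqrt l/N$ in absolute value.
- On every interval $E$ of $\lceil N\rceil$ indices, $|\sum_{E}\chi(u_i)|\le\lambda\sqrt N$ and at least half of the $u_i$ lie in $[-b,b]$.

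Under any parameter, the true noise vector is admissible w.o.p.

Suppose that $u$ and $\xi$ are both admissible for $z$, and put $h=u-\xi$. The first condition gives $|h_i-h_j|\le2\lambda|i-j|^{1/2}/N$. So $h$ oscillates by at most $2\lambda N^{-1/2}$ on each $E$. If $\min_Eh=x>0$, the second condition gives
$$2\lambda\sqrt N\ge\sum_{i\in E}[\chi(\xi_i+h_i)-\chi(\xi_i)]\gtrsim N\min(x,1),$$
so $x\lesssim\lambda N^{-1/2}$. The case $\max_Eh<0$ is symmetric. Hence $\|h\|_*\lesssim\lambda$, and $h\in\mathcal C$.

Let $p_\theta^{\rm bad}(z)$ be the part of the integral $p_\theta(z)$ over inadmissible $u$. When $\xi$ is admissible, we have shown that $0\le p_\theta-p_\theta^{\mathcal C}\le p_\theta^{\rm bad}$. Moreover,
$$E_0\big[p_\theta^{\rm bad}(z)/p_0(z)\big]=P_\theta(\text{the true noise is inadmissible}).$$
By Markov's inequality, $(p_\theta-p_\theta^{\mathcal C})/p_0\le N^{-2}$ w.o.p. This holds for $\theta_0$ too. Combining with (9), w.o.p.
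$$p_\theta(z)/p_0(z)=(1+O(v))\,e^{\ell^G_\theta(\tilde z)}+O(N^{-2}). \tag{10}$$

**Step 5: strong approximation.** We use the Komlós–Major–Tusnády approximation in Sakhanenko's moment form [8, 13]. It states that if $\eta_1,\dots,\eta_m$ are i.i.d. and standardised and $q>2$, they can be coupled with i.i.d. standard normal $\xi'_i$ so that
$$E\max_j\Big|\sum_{i\le j}(\eta_i-\xi_i')\Big|^q\le C_q\,m\,E|\eta_1|^q .$$
Take $q$ large, and take the coupling independent of $w$. Then all partial sums of $y=\eta-\xi'$ are at most $N^{\tau/4}$ in absolute value, with probability $1-O(N^{-2})$. The vector $z'=w+D\xi'$ has density $q_0$, and this coupling of $z$ and $z'$ does not depend on $\theta$.

On that event, summation by parts and (3) give
$$|\langle y,u\rangle|\le N^{\tau/4}\Big(\|u\|_\infty+\sum_i|u_{i+1}-u_i|\Big)\lesssim N^{\tau/4}\frac{\sqrt m}N\langle Au,u\rangle^{1/2}.$$
Since $G_0D=\Theta_0^{-1}DA^{-1}$, it follows that
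$$|NG_0Dy|\lesssim|A^{-1/2}y|\lesssim N^{\tau/4}\sqrt m/N .$$
Each coordinate of $NG_\theta\tilde z$ and of $NG_\theta z'$ has variance $(G_\theta G_0^{-1}G_\theta)_{ii}\lesssim1/N$. Both vectors therefore have norm $\prec\sqrt{m/N}$.

From $G_0-G_\theta=G_0\operatorname{diag}(s)G_\theta$ we get
$$\ell_\theta^G(\tilde z)-\ell_\theta^G(z')=\tfrac12\big\langle NG_0Dy,\ \operatorname{diag}(s)\,NG_\theta(\tilde z+z')\big\rangle .$$
This is $O(vN^{\tau/2}mN^{-3/2})=O(v)$ with probability $1-O(N^{-2})$. Combine this with (10) and $\ell^G_\theta(z')\prec N^{-\tau/2}$. With probability $1-O(N^{-2})$,
$$\Big|\log\frac{p_\theta(z)}{p_0(z)}-\ell_\theta^G(z')\Big|\lesssim v\qquad\text{and}\qquad\Big|\log\frac{p_\theta(z)}{p_0(z)}\Big|\le1 .$$
Exchanging $\theta$ and $\theta_0$ gives the second bound under $\theta$ as well. Since $N^{-2}\le v^2$, the two blocks are matched. ∎

**Proof of Theorem 2.** We may assume $v\le N^{-1/4}$, since otherwise the bound is trivial. Write $\mathcal P^\pm_G$ for the block products with Gaussian noise. By Lemmas 5 and 6 and Proposition 8, the four experiments $\mathcal P_f^\pm$ and $\mathcal P_G^\pm$ are within $O(v\sqrt K)$ of each other. By (2),
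$$\Delta(\mathcal E_n^f,\mathcal P_G^-)\lesssim v\sqrt K\le vn^{1/8+\tau/4}\qquad\text{on }U(\theta_0,v). \tag{11}$$
Apply this to $f$ and to the Gaussian density, with $\tau$ small. ∎

## 5. From Gaussian blocks to white noise

The next lemma is a directional version of the Stein-kernel transport bound of Ledoux, Nourdin and Peccati [9]. Stein's method has also been used for strong approximation by Chatterjee [4]. The hypothesis of the lemma involves only the symmetric part of $M$, while the conclusion involves $M^\top$. We exploit this freedom by making $M$ triangular in a Haar basis.

**Lemma 9.** Let $F$ be a random vector in $\mathbb R^d$ and $M$ a random $d\times d$ matrix, both square integrable. Suppose that
$$E\langle F,\nabla\phi(F)\rangle=E\langle\mathrm{Id}+M,\nabla^2\phi(F)\rangle_{HS}\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^d).$$
Then there is a single coupling of $F$ with a standard normal vector $Z$ such that
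$$E\langle x,F-Z\rangle^2\le E|M^\top x|^2\qquad\text{for all }x\in\mathbb R^d.$$

*Proof.* Let $Z'$ be standard normal and independent of $(F,M)$. Put $F_t=F\cos t+Z'\sin t$ for $0\le t\le\pi/2$. The hypothesis and Gaussian integration by parts give
$$\frac d{dt}E\phi(F_t)=-\sin t\cos t\;E\langle M,\nabla^2\phi(F_t)\rangle_{HS}=-\cos t\;E\langle\nabla\phi(F_t),MZ'\rangle .$$
So the laws of $F_t$ form a weakly continuous solution of the continuity equation, with square-integrable velocity field
$$b_t(y)=-\cos t\;E[MZ'\mid F_t=y].$$

The superposition principle [2, Theorem 8.2.1] states that such a solution is the family of marginals of a random absolutely continuous curve $\Xi$ with $\dot\Xi_t=b_t(\Xi_t)$. By Minkowski's and Jensen's inequalities,
$$\|\langle x,\Xi_0-\Xi_{\pi/2}\rangle\|_{L^2}\le\int_0^{\pi/2}\cos t\;\|\langle x,MZ'\rangle\|_{L^2}\,dt=(E|M^\top x|^2)^{1/2}.$$
The endpoints of $\Xi$ give the coupling. ∎

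The *white noise block* observes $dZ=\sqrt2\,\theta^{1/4}dt+N^{-1/2}dW$ on the time interval of the block. The product of these blocks is $\mathcal G_n$.

**Proposition 10.** Let $\alpha>1/2$ and $N^{-\alpha/2}\le v\le N^{-1/4}$. Suppose $\theta_0$ equals a constant $t$ on the block. Then the lower Gaussian block and the white noise block are matched on $\mathcal S_\alpha\cap U(\theta_0,v)$.

*Proof.* The assumptions give $K^{-2\alpha}\lesssim v^2$ and $LN^{-2\alpha}\lesssim v^2$. Equip vectors with the inner product $\langle g,g'\rangle_\iota=\iota\sum g_ig_i'$, where $\iota=(8Nt^{3/2})^{-1}$.

**The Haar basis.** Bisect the index set repeatedly, as evenly as possible, until the pieces have length $\asymp N$. Let this take $l_0$ generations. Let $\Pi_l$ be the projection onto vectors that are constant on the $2^l$ pieces of generation $l$, and put $\Pi_{-1}=0$.

Let $(e_k)$ be the orthonormal Haar basis of the range of $\Pi_{l_0}$. Say that $e_k$ has level $l(k)=l$ if it lies in the range of $\Pi_l-\Pi_{l-1}$. There are at most $2^l$ vectors of level $l$. Each is a combination of at most two interval indicators with bounded coefficients.

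Put $\bar s=\Pi_{l_0}s$. Then $\|s-\bar s\|_\infty\lesssim N^{-\alpha}$, and by (4)
$$E(F(s)-F(\bar s))^2\lesssim LN^{-2\alpha}\lesssim v^2. \tag{12}$$

**The Stein matrix.** Define the symmetric random bilinear form
$$T(g,g')=\tfrac12\langle B_g\zeta,B_{g'}\zeta\rangle-\langle g,g'\rangle_\iota .$$
Its mean is $J(g,g')-\langle g,g'\rangle_\iota$, so (6) gives $|ET(e_k,g)|\lesssim\|g\|_\infty$. By (4),
$$\operatorname{Var}T(e_k,g)\le\|B_{e_k}\|_{HS}^2\|B_g\|^2\lesssim\|g\|_\infty^2 .$$
Hence
$$ET(e_k,g)^2\lesssim\|g\|_\infty^2. \tag{13}$$

Since $\nabla_\zeta F(g)=B_g\zeta$, Gaussian integration by parts shows that the vector $(F(e_k))_k$ satisfies the hypothesis of Lemma 9 with the matrix $T_{jk}=T(e_j,e_k)$. Hessians are symmetric, so the hypothesis also holds with
$$M_{jk}=\begin{cases}2T_{jk},&l(j)>l(k),\\ T_{jk},&l(j)=l(k),\\ 0,&l(j)<l(k).\end{cases}$$

Let $x$ be the vector of Haar coefficients of $\bar s$. Then
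$$(M^\top x)_k=T(e_k,g_{l(k)}),\qquad g_l=(\bar s-\Pi_ls)+(\bar s-\Pi_{l-1}s).$$
We have $\|g_0\|_\infty\lesssim v$. For $l\ge1$ the Hölder condition gives $\|g_l\|_\infty\lesssim(K2^l)^{-\alpha}$. By (13) and $\alpha>1/2$,
$$E|M^\top x|^2\lesssim v^2+K^{-2\alpha}\sum_{l\ge1}2^{l(1-2\alpha)}\lesssim v^2. \tag{14}$$

**The coupling.** Identify a vector $g$ with the corresponding step function of time, set to zero on the two deleted sampling intervals. Put
$$\mathsf W(g)=\sqrt{N/(8t^{3/2})}\int g\,dW .$$
This Gaussian process has covariance $\langle g,g'\rangle_\iota$, so $(\mathsf W(e_k))_k$ is standard normal. Couple it with $(F(e_k))_k$ by Lemma 9, and extend the coupling to $(\zeta,W)$ through conditional laws. The construction does not depend on $\theta$. By (14),
$$E(F(\bar s)-\mathsf W(\bar s))^2\lesssim v^2 .$$

The white noise log-likelihood ratio is $S-\frac12\operatorname{Var}S$, where
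$$S=\sqrt{2N}\int(\theta^{1/4}-t^{1/4})\,dW .$$
It is Gaussian with variance $O(v^2L)$, so the white noise block is tame. Since $\sqrt2(\theta^{1/4}-t^{1/4})=(\theta-t)/\sqrt{8t^{3/2}}+O(v^2)$,
$$E(S-\mathsf W(\bar s))^2\lesssim L(v^4+N^{-2\alpha})+v^2/N\lesssim v^2 .$$
With (12), this gives $\|F(s)-S\|_{L^2}\lesssim v$. The variances of $F(s)$ and $S$ are bounded, so they also differ by $O(v)$. The claim now follows from (5). ∎

## 6. Proofs of Theorems 1 and 3

### Proof of Theorem 1(a)

Put $v=N^{-\alpha/(2\alpha+1)+\tau}$, with $\tau$ so small that $v\le N^{-1/4}$. Then also $v\ge N^{-\alpha/2}$.

**Preliminary estimators.** From the odd-numbered lower blocks we construct an estimator $\hat\theta$ that is constant on each block, has values in a finite subset of $[c,R]$, and satisfies $\|\hat\theta-\theta\|_\infty\le v$ w.o.p.

Choose $u\ne0$ with $\phi=Ee^{\mathrm iu\xi_1}\ne0$, and put $k=\lceil N\rceil$. Take a run of $2k$ consecutive observations inside a lower block. Let $\Phi_1,\Phi_2$ be the averages of $e^{\mathrm iuY_j}$ over its two halves. The statistic $k|\Phi_2-\Phi_1|^2$ depends only on the increments within the run.

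Let $x_j\prec N^{-1/2}$ be $X_{j/n}$ minus the value of $X$ at the start of the run. Let $\bar x_a$ and $\bar\phi_a$ be the averages of $x_j$ and $e^{\mathrm iu\xi_j}$ over half $a$. Expand $e^{\mathrm iux_j}$ to first order, and apply Hoeffding's inequality conditionally on $X$ to the average of $(e^{\mathrm iu\xi_j}-\phi)x_j$. Up to a common phase,
$$\Phi_a=\bar\phi_a+\mathrm iu\phi\,\bar x_a+O_\prec(N^{-1}).$$
Hence
$$k|\Phi_2-\Phi_1|^2=V+O_\prec(N^{-1/2}),\qquad V=k\,|\bar\phi_2-\bar\phi_1+\mathrm iu\phi(\bar x_2-\bar x_1)|^2 .$$

The variables $V$ from disjoint runs are independent and have bounded moments. The difference $\bar x_2-\bar x_1$ is a sum of the $w_j$ with tent weights whose squares add up to $2k/3+O(1)$. For a run at time $t$ this gives
$$EV=2(1-|\phi|^2)+\tfrac23u^2|\phi|^2\theta(t)+O(N^{-\alpha}).$$

Let $b=N^{-1/(2\alpha+1)}$, which is much larger than the block duration $1/K$. For each block, average the statistic over $\asymp bN$ disjoint runs in odd blocks within time distance $b$, and solve for $\theta$. The error is
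$$\prec b^\alpha+(bN)^{-1/2}\asymp N^{-\alpha/(2\alpha+1)}.$$
Rounding to a grid of mesh $1/N$ in $[c,R]$ gives $\hat\theta$.

Averaging $dZ$ over the even white noise blocks in the same windows, and inverting $\theta\mapsto\sqrt2\theta^{1/4}$, gives an estimator with the same properties.

**Globalisation.** Let $\mathcal P$ be either $\mathcal P_f^-$ or $\mathcal P_f^+$. Split $\mathcal P$ and $\mathcal G_n$ into their odd and even blocks. Let $\theta_0$ be constant on each block. By Lemmas 5 and 6 and Propositions 8 and 10,
$$\Delta(\mathcal P_{\rm even},\mathcal G_{\rm even})+\Delta(\mathcal P_{\rm odd},\mathcal G_{\rm odd})\lesssim v\sqrt K\qquad\text{on }\mathcal S_\alpha\cap U(\theta_0,v).$$

Compute $\hat\theta$ from $\mathcal P_{\rm odd}$, and apply the kernels for the centre $\hat\theta$ to the independent even factor. This shows that, on all of $\mathcal S_\alpha$,
$$\Delta(\mathcal P_{\rm odd}\otimes\mathcal P_{\rm even},\ \mathcal P_{\rm odd}\otimes\mathcal G_{\rm even})\lesssim v\sqrt K.$$
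Next compute $\hat\theta$ from $\mathcal G_{\rm even}$ and replace the odd factor in the same way. We obtain $\Delta(\mathcal P_f^\pm,\mathcal G_n)\lesssim v\sqrt K$. By (2),
$$\Delta(\mathcal E_n^f,\mathcal G_n)\lesssim v\sqrt K\le N^{-\frac{2\alpha-1}{8\alpha+4}+\frac{3\tau}2}.$$
Since $\tau$ can be taken arbitrarily small, (a) follows. ∎

### Proof of Theorem 1(b)

The threshold $1/2$ is familiar from density estimation and regression [3]. To exclude every Gaussian shift, we show that equivalence would force the score of a single short bump to be nearly Gaussian.

**A finite subexperiment.** Let $\theta_0\equiv(c+R)/2$. Choose $M\asymp N$ disjoint runs of $\lceil N\rceil$ indices in the middle halves of the lower blocks. Let $\beta_j\ge0$ be a tent function of height $aN^{-1/2}$ on the time interval of the $j$th run. For a small fixed $a>0$ and $\alpha\le1/2$, all the functions
$$\theta_\omega=\theta_0+\sum_j\omega_j\beta_j,\qquad\omega\in\{\pm1\}^M,$$
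belong to $\mathcal S_\alpha$. Restrict all experiments to these parameters and $\theta_0$. By (11) with $v=N^{-1/2}$, we may replace $\mathcal E_n^f$ by $\mathcal P_G^-$.

Let $\Lambda_\omega$ be the likelihood ratios of $\mathcal P_G^-$. Put $F_j=F(\beta_j)$, identifying $\beta_j$ with its vector of averages over sampling intervals. Since $Kv^2\sqrt L\to0$, summing (5) over the blocks gives
$$\log\Lambda_\omega=\sum_j\omega_jF_j-\tfrac12\operatorname{Var}\Big(\sum_j\omega_jF_j\Big)+o_{L^4}(1). \tag{15}$$
Here and below, all statements are uniform in $\omega$.

By (4), $\log\Lambda_\omega$ is bounded in $L^4$. Also $E\Lambda_\omega^2=\prod_{\rm blocks}\det(\mathrm{Id}-B_s^2)^{-1/2}$ is bounded. Because $B_{\beta_j}\ge0$ and $G_{ii}\lesssim1/N$, and by the last part of Lemma 7, there is a constant $C$ with
$$\sqrt N F_j\ge-\tfrac12\sqrt N\operatorname{tr}B_{\beta_j}\ge-C,\qquad\operatorname{Var}(\sqrt NF_j)\ge1/C. \tag{16}$$

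**Equivalence gives a coupling.** Suppose that, along a subsequence, the distance to Gaussian shifts $(Q_\omega)$ tends to zero. By sufficiency we may take their observation $Z$ to be finite-dimensional. Their likelihood ratios have the form
$$\Lambda'_\omega=\exp\big(S_\omega-\tfrac12\operatorname{Var}S_\omega\big),$$
where $(S_\omega)$ is a centred Gaussian process under $Q_0$.

Take a kernel from $\mathcal P_G^-$ to $(Q_\omega)$ with error $\epsilon_n\to0$. Compose it with a maximal coupling, so that it maps $P_0$ exactly to $Q_0$. This changes the output with $P_0$-probability $O(\epsilon_n)$. Since $E\Lambda_\omega^2$ is bounded, it changes the output with $P_\omega$-probability $O(\sqrt{\epsilon_n})$.

The new kernel defines a coupling of $P_0$ and $Q_0$. Under it, $\bar\Lambda_\omega=E[\Lambda_\omega\mid Z]$ satisfies $E|\bar\Lambda_\omega-\Lambda_\omega'|\to0$.

Kernels do not decrease Hellinger affinity. The kernel in the reverse direction therefore gives
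$$E\sqrt{\Lambda_\omega}\ge E\sqrt{\Lambda'_\omega}-o(1)=E\sqrt{\bar\Lambda_\omega}-o(1).$$
Consequently,
$$E\Big[\big(\sqrt{\Lambda_\omega}-\sqrt{\bar\Lambda_\omega}\big)^2\Big/\sqrt{\bar\Lambda_\omega}\Big]=2\Big(E\sqrt{\bar\Lambda_\omega}-E\sqrt{\Lambda_\omega}\Big)\to0 .$$
Since $\bar\Lambda_\omega$ and $\log\Lambda_\omega$ are tight, $\log\Lambda_\omega-\log\Lambda'_\omega\to0$ in probability.

The variables $\log\Lambda'_\omega$ are then tight. They are Gaussian, so they are bounded in $L^4$, and the convergence holds in $L^2$. Centring and using (15), we get
$$\sup_\omega E\Big(S_\omega-\sum_j\omega_jF_j\Big)^2\to0 .$$

**The contradiction.** The variables $S_j=2^{-M}\sum_\omega\omega_jS_\omega$ are centred Gaussian. Bessel's inequality on $\{\pm1\}^M$ gives $\sum_jE(S_j-F_j)^2\to0$. Since $M\asymp N$, there is $j=j_n$ with
$$E(\sqrt NS_j-\sqrt NF_j)^2\to0 .$$
A centred Gaussian variable whose variance is bounded away from zero stays at a positive $L^2$ distance from all variables bounded below by $-C$. This contradicts (16). ∎

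### Proof of Theorem 3

Choose $c<\min\theta_0$ and $R>\max\theta_0$. For finitely many directions $g$, (11) with $v\asymp N^{-1/2}$ reduces the claim to $\mathcal P_G^-$. As in (15), the log-likelihood ratio there is
$$\sum_{\rm blocks}\big[F(s)-\tfrac12J(s,s)\big]+o_P(1),\qquad s=N^{-1/2}g .$$

Freeze $\theta_0$ on each block. This changes $G$ by a factor $1+o(1)$ in the order of quadratic forms, and hence changes $\|B_s\|_{HS}$ by a factor $1+o(1)$. Freezing $g$ on each block changes $\sum J(s,s)$ by $o(1)$, by (4).

For constant values $t$ and $g$, (6) gives
$$J(s,s)=\frac{g^2}N\Big(\frac m{8Nt^{3/2}}+O(1)\Big).$$
Since $K/N\to0$, we conclude that $\sum J(s,s)\to\frac18\int g^2\theta_0^{-3/2}$.

The sum $\sum F(s)$ is linear in $g$. It is a centred Gaussian quadratic form whose operator norm tends to zero, so it is asymptotically normal, jointly in the directions. This proves convergence to the Gaussian shift. Undoing the scaling of Section 2 produces the factor $\sqrt I$.

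The convolution and minimax theorems [14, Section 3.11] now apply. The bound is the squared dual norm of $g\mapsto\int g$, which by Cauchy–Schwarz equals $8I^{-1/2}\int\sigma_0^3$. ∎

## 7. An adaptive efficient estimator

We replace short groups of observations by a nonlinear location statistic, chosen to minimise realised variance. We then apply a matrix form of the spectral estimator of [12, 1]. Nonlinear pre-averaging by M-estimators was proposed by Mykland and Zhang [10]. In this section the symbols $K$, $D$, $W$ and $h$ have new meanings.

### Construction

Fix a sequence $g_1,g_2,\dots$ in $C_c^\infty(\mathbb R)$ that is dense in that space for the $C^1$ norm. By inserting zeros we may assume $\|g_r\|_{C^2}\le r$.

Let $k=\lceil\log n\rceil$ and $h=k/n$. For $y\in\mathbb R^k$ with mean $\bar y$, put
$$T_g(y)=\bar y+\frac1k\sum_{i=1}^kg(y_i-\bar y).$$
Apply $T_g$ to consecutive groups of $k$ observations. Let $Z_j^g$ be the value on group $j+1$ minus the value on group $j$.

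*Training.* With $J=\lceil n^{2/3}\rceil$, put
$$\hat d_g^2=\frac1{2J}\sum_{j\le J}(Z^g_j)^2 .$$
Let $\hat g$ minimise this over $g_1,\dots,g_k$, and put $\hat d=\hat d_{\hat g}$.

*Estimation.* Divide the groups after the first $J+1$ into $K=\lfloor n^{1/8}\rfloor$ blocks of $p+1$ groups each, with $p$ maximal. Let $Z_{(b)}\in\mathbb R^p$ collect the differences $Z_j^{\hat g}$ within block $b$. Let $D$ be the $p\times(p+1)$ difference matrix. For $H>0$ put
$$\Gamma=(\mathrm{Id}+H^2DD^\top)^{-1},\qquad W=4H\Gamma^2,\qquad Q_b(H)=Z_{(b)}^\top WZ_{(b)}-\hat d^2\operatorname{tr}(D^\top WD).$$
Let $H_*=\hat d/\sqrt h$. Put $t_b=KQ_{b-1}(H_*)$ if $b\ge2$ and this number is positive, and $t_b=1$ otherwise. The estimator is
$$\widehat{IV}_n=\sum_{b=1}^KQ_b\big(H_*/\sqrt{t_b}\big).$$

### Proof of Theorem 4

By truncation we may assume that $\mu$, $\sigma$ and $1/\sigma$ are bounded. Stable convergence is preserved under an equivalent change of measure with $\mathcal F_1$-measurable density, so by Girsanov's theorem we may take $\mu=0$. Since $T_g$ commutes with translations, we may assume $E\xi_1=0$. The notation $\tilde O$ hides powers of $\log n$.

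**Step 1: the training step finds the Fisher information.** Let $d_g^2=\operatorname{Var}T_g(\xi_1,\dots,\xi_k)$. Integration by parts gives
$$E\Big[T_g\sum_i\psi(\xi_i)\Big]=E\sum_i\partial_iT_g=1 .$$
By Cauchy–Schwarz, $kd_g^2\ge1/I$.

For fixed $g$, Taylor expansion gives
$$T_g(\xi)=\frac1k\sum_i\big[(1-Eg'(\xi_1))\xi_i+g(\xi_i)\big]+O_{L^2}(1/k).$$
So $kd_g^2$ converges to the variance of the bracket. This limit is continuous in $g$ for the $C^1$ norm.

We have $Eg'(\xi_1)=E(g\psi)(\xi_1)$, and $C_c^\infty$ is dense in $L^2(f)$. So we can choose $g$ close to $\psi/I$ in $L^2(f)$ with $Eg'(\xi_1)=1$, and the limit is then close to $1/I$. Hence $\min_{r\le k}kd_{g_r}^2\to1/I$.

For $g\in\{g_1,\dots,g_k\}$, write the statistic of group $j$ as $X_{(j-1)h}+e_j+r_j$, where $e_j$ is $T_g$ applied to the noise alone. The $e_j$ are i.i.d., independent of $\mathcal F_1$, with eighth moments $\tilde O(1)$.

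The first two derivatives of $T_g$ are $\tilde O(1)$. Expand around the noise vector of the group. This gives $r_j=r_j'+r_j''$, where the linear terms $r'_j$ are martingale differences of conditional $L^2$ size $\tilde O(n^{-1/2})$, and $r_j''$ has conditional $L^2$ size $\tilde O(n^{-1})$. In particular, $E|\hat d_g^2-d_g^2|=\tilde O(n^{-1/3})$.

Put $d=d_{\hat g}$. A union bound over the $k$ candidates shows that, with probability tending to one,
$$|\hat d^2-d^2|\le n^{-0.3},\qquad kd^2=1/I+o(1), \tag{17}$$
where the $o(1)$ term is bounded deterministically. On the exceptional event, replace $\hat g$ by the true minimiser and $\hat d$ by its true standard deviation. Then (17) always holds.

**Step 2: one block.** Let block $b$ cover the time interval $[s_{b-1},s_b]$. Let $\mathcal A_b$ be generated by $\mathcal F_{s_b}$ and the noise up to time $s_b$, and write $E_b=E[\,\cdot\mid\mathcal A_{b-1}]$. The training output is $\mathcal A_0$-measurable.

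Let $H\asymp H_*$ be $\mathcal A_{b-1}$-measurable. Then
$$d^2\asymp hH^2,\qquad hH\asymp n^{-1/2},\qquad ph\sim1/K .$$
Apply (3) and (6) with $H$ in place of $N$ and $t=1$, and use $D^\top WD\le4H^{-1}(\mathrm{Id}+H^2D^\top D)^{-1}$. We get
$$W_{jj}\lesssim1,\qquad\sum_j|W_{jj}-1|\lesssim H,\qquad\|D^\top WD\|\lesssim H^{-1},\qquad(D^\top WD)_{jj}\lesssim H^{-2}. \tag{18}$$
Since $\|W\|\le4H$, also $\|W\|_{HS}^2\lesssim pH$ and $\|WD\|_{HS}^2\lesssim p/H$.

We have $Z_{(b)}=w+De+Dr$, where $w_j$ is the increment of $X$ over group $j$. Let $\nu_j$ be the integral of $\sigma^2$ over that group, and put
$$U_b=(w+De)^\top W(w+De)-d^2\operatorname{tr}(D^\top WD)-\sum_jW_{jj}\nu_j .$$
Then $E_bU_b=0$. By (18),
$$E_b|W^{1/2}(w+De)|^2\lesssim1/K,\qquad E_b|W^{1/2}Dr|^2=\tilde O(1/(Kn)),\qquad\operatorname{tr}(D^\top WD)=\tilde O(1/K).$$
Together with (17) and $\sum_j|W_{jj}-1|\nu_j\lesssim n^{-1/2}$, these give
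$$Q_b(H)=\int_{s_{b-1}}^{s_b}\sigma_t^2\,dt+U_b+\rho_b,\qquad E_b|\rho_b|\lesssim K^{-1}n^{-0.29}. \tag{19}$$

Put $\sigma_b=\sigma_{s_{b-1}}$. Define $U_b^0$ like $U_b$, with $\nu_j$ replaced by $\sigma_b^2h$ and $w_j$ replaced by $w_j^0$, which is $\sigma_b$ times the increment of $B$.

For martingale differences $x_j,y_j$, orthogonality and Burkholder's inequality give
$$\Big\|\sum_{i<j}W_{ij}x_iy_j\Big\|_{L^2}\lesssim\|W\|_{HS}\max_i\|x_i\|_{L^4}\max_j\|y_j\|_{L^4}.$$
Apply this conditionally to the pairs $(w-w^0,w)$ and $(w^0,w-w^0)$. The cross term $(w-w^0)^\top WDe$ has conditional second moment at most $d^2\|WD\|_{HS}^2\max_jE_b(w_j-w_j^0)^2$. The diagonal terms have conditional second moment $O(ph^2)$. Hence
$$E_b(U_b-U_b^0)^2\lesssim\frac{\epsilon_b}{K\sqrt n},\qquad\epsilon_b=\Big(E_b\sup_{[s_{b-1},s_b]}|\sigma-\sigma_b|^4\Big)^{1/2}+\frac1H. \tag{20}$$
The $\epsilon_b$ are bounded, and $\max_bE\epsilon_b\to0$ by continuity of $\sigma$.

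Conditionally on $\mathcal A_{b-1}$, the variable $U_b^0$ is a centred quadratic form in independent variables. Its variance is
$$2\big\|W^{1/2}(\sigma_b^2h\,\mathrm{Id}+d^2DD^\top)W^{1/2}\big\|_{HS}^2+\tilde O(ph^2).$$
The second term is the contribution of the noise kurtosis, bounded by the last inequality in (18). Thus $E_b(U_b^0)^2\lesssim ph^2H\asymp1/(K\sqrt n)$.

If $H\sim H_*/\sigma_b$, the middle matrix is $(1+o(1))\sigma_b^2h\Gamma^{-1}$ in the order of quadratic forms. Since $\operatorname{tr}W\sim p$, in that case
$$E_b(U_b^0)^2\sim8\sigma_b^4h^2Hp\sim\frac{8\sigma_b^3\,d\sqrt h}{K}\sim\frac{8\sigma_b^3}{K\sqrt{nI}}. \tag{21}$$

Whittle's inequality [15] bounds the fourth central moment of a quadratic form in independent standardised variables by a constant times their largest eighth moment times the fourth power of the Hilbert–Schmidt norm. Hence
$$E_b(U_b^0)^4=\tilde O\big(1/(K^2n)\big). \tag{22}$$

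**Step 3: summation.** First take $H=H_*$. The variable $KU_b$ has variance $O(K/\sqrt n)$, and $E|K\rho_b|\lesssim n^{-0.29}$. Since $K^2/\sqrt n\to0$ and $Kn^{-0.29}\to0$, a union bound gives
$$\max_{b\ge2}|t_b-\sigma_b^2|\to0\quad\text{in probability}.$$
We may therefore clip $t_b$ to a fixed compact subset of $(0,\infty)$ and apply Step 2 with $H=H_*/\sqrt{t_b}$.

The time not covered by blocks is $\tilde O(n^{-1/3})$. By (19), (20) and orthogonality of martingale differences,
$$n^{1/4}\Big(\widehat{IV}_n-\int_0^1\sigma_t^2\,dt\Big)=\sum_b\zeta_b+o_P(1),\qquad\zeta_b=n^{1/4}U_b^0 .$$
We have $E_b\zeta_b=0$ and $E_b\zeta_b^2\lesssim1/K$. By (21) and (22),
$$\sum_bE_b\zeta_b^2\to V:=8I^{-1/2}\int_0^1\sigma_t^3\,dt\quad\text{in probability},\qquad\sum_bE\zeta_b^4\to0 .$$

**Step 4: stable convergence.** Let $M$ be a square-integrable $(\mathcal F_t)$-martingale, with increment $M_{(b)}$ over block $b$. We claim that
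$$\sum_bE\big|E_b[M_{(b)}\zeta_b]\big|\to0. \tag{23}$$
By Cauchy–Schwarz the sum is $O(\|M_1\|_{L^2})$. By the Kunita–Watanabe decomposition it therefore suffices to treat two cases: $M$ orthogonal to $B$, and $M=\int a\,dB$ with $a$ bounded, simple and predictable.

Integrating out the noise of block $b$ turns $\zeta_b$ into a centred quadratic form in Brownian increments. This form is a stochastic integral against $B$, so each term vanishes in the first case. It is also an even function of the increments. So each term vanishes in the second case as well, except on the boundedly many blocks where $a$ jumps, and those terms are $O(1/K)$. This proves (23).

Fix $u\in\mathbb R$ and put $\phi_b=E_be^{\mathrm iu\zeta_b}=1+O(1/K)$. Then $\prod_b\phi_b\to e^{-u^2V/2}$ in probability, and
$$\mathcal M_b=\prod_{l\le b}e^{\mathrm iu\zeta_l}/\phi_l$$
is a bounded martingale.

Let $\Upsilon$ be bounded and $\mathcal F_1$-measurable, and put $M_t=E[\Upsilon\mid\mathcal F_t]$. Then
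$$E[\Upsilon\mathcal M_K]-E\Upsilon=\sum_bE\big[\mathcal M_{b-1}\phi_b^{-1}E_b(M_{(b)}e^{\mathrm iu\zeta_b})\big].$$
Expand the exponential to first order. The linear terms tend to zero by (23). The remainder is $O\big((\sum_bE\zeta_b^4)^{1/2}\big)$. So $E[\Upsilon\mathcal M_K]\to E\Upsilon$.

Applying this with $\Upsilon e^{-u^2V/2}$ in place of $\Upsilon$ gives
$$E\big[\Upsilon e^{\mathrm iu\sum_b\zeta_b}\big]\to E\big[\Upsilon e^{-u^2V/2}\big],$$
which is the asserted stable convergence. ∎

For deterministic $\sigma$, these estimates depend on $\sigma$ only through its upper and lower bounds and its modulus of continuity. The limit law is therefore the same along the local alternatives of Theorem 3. Thus $\widehat{IV}_n$ is regular and efficient whenever (R) holds and $E\xi_1^8<\infty$, and not knowing $f$ costs nothing asymptotically.
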